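\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=28mm,vmargin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
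\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}
\title{Semiampleness of Hodge line bundles for complex variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Hodge semiampleness requires neither a lattice nor any
condition on the local monodromy. Let $L$ be the extended Hodge line of
a polarized complex variation of Calabi--Yau type on the interior of a
proper log smooth pair. Then $L$ is semiample if and only if it is
numerically integrable and has torsion combinatorial monodromy. The same
holds for nonnegative real combinations of such lines.

The proof rests on a characterization of semiample line bundles on
arbitrary proper complex algebraic spaces, in which no equivalence
relation is assumed to be algebraic. Its main ingredient is a finiteness
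theorem for polarized correspondences, which we obtain from a
holomorphic Lefschetz formula.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a log smooth pair $(X,D)$ over $\C$, with $X$ a connected proper
algebraic space, and write $U$ for the complement of $D$. A polarized
complex variation of Hodge structures on $U$ is of \emph{Calabi--Yau
type} (CY type) if its highest nonzero Hodge bundle has rank one. The
growth of the Hodge metric extends this bundle to a class
\[
 L\in\Pic(X)_\R=\Pic(X)\otimes_\Z\R,
\]
the \emph{Hodge line}. For unipotent local monodromy it is the Schmid
extension. We ask when $L$ is \emph{semiample}, that is, a nonnegative
real combination of semiample line bundles. For the class of a line
bundle this agrees with the usual notion.

Call a complete integral curve \emph{null} if it has $L$-degree zero.
A semiample class has the following two properties.
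\begin{itemize}
\item[(I)] \emph{Numerical integrability.} If $Z\subset X$ is a
positive-dimensional integral closed subspace with $L^{\dim Z}\cdot Z=0$,
then a very general point of $Z$ lies on a null curve in $Z$.
\item[(T)] \emph{Torsion combinatorial monodromy.} If $c:C\to X$ is a
morphism from a proper curve with at worst nodes, and $c^*L$ has degree
zero on every component, then $c^*L=0$ in $\Pic(C)_\R$.
\end{itemize}
For a line bundle, the conclusion of (T) says that $c^*L$ is torsion.

Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT} introduced these
conditions, in a slightly different form, for integral variations with
unipotent local monodromy. They proved by o-minimal GAGA that the
conditions imply semiampleness, and deduced the b-semiampleness
conjecture. Their work builds on results of Green--Griffiths--Robles on
the Griffiths line; see \cite[\S1.1]{BFMT}. Hu--Liu--Shen
\cite[Theorem 1.1]{HLS} gave a second proof, which replaces
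o-minimality by frames of a power of $L$ near chains of null curves.

Both proofs use the lattice to control the equivalence relation
generated by null curves. A minimal integral Hodge structure is constant
on each class, and the locus of a fixed integral isomorphism type is
algebraic. This argument already fails with rational coefficients: on a
modular curve, the rational Hodge structure is constant along infinite
Hecke orbits. We show that the required finiteness follows instead from
(T). This gives the theorem for all polarized complex variations.

\begin{theorem}[Hodge semiampleness for complex variations;
Theorem~\ref{thm:main}]\label{intro:main}
Let $(X,D)$ be a log smooth pair with $X$ a proper algebraic space. Let
$L$ be the Hodge line of a polarized complex variation of CY type on
$X\setminus D$, or a nonnegative real combination of such lines. Then
$L$ is semiample if and only if it satisfies \textup{(I)} and
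\textup{(T)}.
\end{theorem}

The monodromy need not be discrete, its traces may be transcendental,
and its local eigenvalues may have infinite order. By taking exterior
powers, the theorem applies to each $\det F^p$ and to the Griffiths line
of any polarized complex variation. Neither condition can be omitted,
even for integral variations \cite[Examples 4.6 and 4.7]{BFMT}.

Theorem~\ref{intro:main} contains \cite[Theorem 1.1]{HLS}. There,
integrability is phrased through period maps, and it implies (I) by
Step~2 of the proof of \cite[Theorem 3.11]{HLS}. We phrase it through
curves because period fibres need not be algebraic without a lattice.
The torsion condition there is equivalent to (T), since the Hodge line
of an integral variation is automatically torsion on normalized null
curves; see the proof of \cite[Lemma 3.5]{HLS}.

Let $\mathbb E(L)$ be the closure of the union of the subspaces $Z$ in
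(I), with its reduced structure. In positive characteristic,
Keel \cite[Theorem 0.2]{Keel99} proved that semiampleness of a nef line
bundle is detected on $\mathbb E(L)$. In characteristic zero this is
false \cite[\S3]{Keel99}, and one needs a thickening of $\mathbb E(L)$
\cite[Theorem 1.4]{Birkar}. No thickening is needed for Hodge lines.

\begin{corollary}[Keel's theorem for Hodge lines]\label{intro:keel}
In Theorem~\ref{intro:main}, $L$ is semiample if and only if its
restriction to the reduced space $\mathbb E(L)$ is semiample.
\end{corollary}

We deduce Theorem~\ref{intro:main} from a statement about arbitrary line
bundles. A closed subspace, possibly nonreduced, is \emph{null} if all
curves in it are null.

\begin{theorem}[Semiampleness criterion;
Theorem~\ref{thm:criterion}]\label{intro:criterion}
A nef line bundle $L$ on a proper complex algebraic space is semiample
if and only if it satisfies \textup{(I)} and there is an integer $a>0$
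such that $L^a|_Z\simeq\cO_Z$ for every null subspace $Z$.
\end{theorem}

The criterion of \cite[Theorem 1.4]{HLS} assumes a closed algebraic
equivalence relation whose classes contain the null curves, together
with frames on analytic neighbourhoods of the classes. An algebraic
relation is also assumed in Keel's theorem on polarized pushouts over
finite fields \cite[Theorem 0.17]{Keel03}. In
Theorem~\ref{intro:criterion}, algebraicity of the relation is part of
the conclusion, and only formal frames occur. We do not know whether $a$
may be allowed to depend on $Z$. For Hodge lines we prove that a uniform
$a$ exists.

The main new step is Proposition~\ref{prop:normal}. Consider finite
correspondences on a projective $d$-fold which preserve an ample line
bundle $A$ and a formal frame of $A$ at every point. They act on
$H^0(Y,\omega_Y\otimes A^n)$, where $Y$ is a resolution. The trace is a
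polynomial in $n$, of degree $d$ for the diagonal and of smaller degree
for every other irreducible correspondence. It follows that distinct
correspondences act by linearly independent operators on the sum of
these spaces for $1\le n\le d+1$. Hence there are only finitely many.

The surrounding induction and Lemma~\ref{lem:horizontal} adapt
\cite[\S3.1 and Appendix A]{HLS} from analytic to formal frames. The
construction of flat covectors combines the lifting argument of
\cite[Lemma 2.13]{BFMT} with the use of Deligne's bigrading in
\cite[Lemma 3.9]{HLS}. To treat arbitrary local monodromy we perturb
parabolic weights, following Arapura--Hao--Li \cite[\S6]{AHL}. We give
proofs of all these steps and do not invoke the semiampleness theorems
of \cite{BFMT,HLS}.

Section~\ref{sec:prelim} collects the Hodge theory that we use.
Section~\ref{sec:diagrams} proves the finiteness theorem and constructs
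invariant sections. Section~\ref{sec:main} proves the three results
above. Appendix~\ref{sec:appendix} treats infinitesimal gluing.

\section{Preliminaries}\label{sec:prelim}

Schemes and algebraic spaces are of finite type over $\C$, points are
closed, and varieties are integral.

\subsection{Hodge lines of complex variations}\label{sec:lines}

Let $\V$ be a polarized complex variation on $U$, with flat bundle
$\mathcal V$ and Higgs bundle $(E,\theta)$, where $E=\bigoplus_pE^p$ and
$E^p=\Gr_F^p\mathcal V$. Filtering sections by the growth of their Hodge
norm makes each $E^p$ a parabolic bundle on $(X,D)$
\cite[\S21.3]{Moc11}. These extensions are the graded pieces of the
Deligne extensions of $\mathcal V$
\cite[Theorem A and the following paragraph]{Deng}. In particular, the
local monodromy is quasi-unipotent exactly when the parabolic weights
are rational.

Suppose that $\V$ is of CY type, with highest piece $F^m=E^m$. Then
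$F^m$ extends to a line bundle $L_0$ on $X$, and there are real numbers
$w_i$ with the following property. For a local frame $s$ of $L_0$, local
equations $z_i$ of the components $D_i$, and every $\varepsilon>0$,
\[
 \prod_i|z_i|^{w_i+\varepsilon}\lesssim\|s\|
 \lesssim\prod_i|z_i|^{w_i-\varepsilon}.
\]
The Hodge line is $L=L_0+\sum_iw_iD_i\in\Pic(X)_\R$. The estimate shows
that it is independent of $L_0$, additive in tensor products, and
compatible with pullback by dominant morphisms of log smooth pairs.
For unipotent local monodromy we take $L_0$ to be the Schmid extension.
Then $w_i=0$, and we regard $L$ as a line bundle.

\subsection{Boundary variations}

Assume that $X$ is projective, and let $j:U\hookrightarrow X$. We use
the following classical results. They concern real variations; a
lattice is not needed once the local monodromy is assumed unipotent.

\begin{lemma}\label{lem:limits}
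Let $\mathbb W$ be a polarized real variation on $U$ with unipotent
local monodromy, and let $\overline{\mathcal W}$ be its canonical
extension with the extended Hodge filtration.
\begin{enumerate}
\item For $x\in X$, a choice of local coordinates gives the fibre
$\overline{\mathcal W}(x)$ its real limit mixed Hodge structure. The
local monodromy logarithms $N_i$ have type $(-1,-1)$. The sub-mixed
Hodge structure
\[
 H_x=\bigcap_i\ker N_i=(j_*\mathbb W_\C)_x
\]
does not depend on the coordinates.
\item Let $c:C\to X$ be a morphism from a smooth connected projective
curve, and let $C^\circ\subset C$ be the dense open set mapping to one
stratum of $(X,D)$. The $H_{c(t)}$, $t\in C^\circ$, form an admissible
graded-polarizable real variation $\mathbb H$ with unipotent local
monodromy. Its canonical extension $\overline{\mathcal H}$ is a
subbundle of $c^*\overline{\mathcal W}$. For $t\in C\setminus C^\circ$,
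the inclusion $H_{c(t)}\subset\overline{\mathcal H}(t)$ is a morphism to
the limit mixed Hodge structure of $\mathbb H$.
\item If $X$ is a curve and $\mathbb W$ is of CY type, its Hodge line
has nonnegative degree. If the degree is zero, the highest Hodge bundle
is a flat subbundle, and its monodromy is unitary.
\end{enumerate}
\end{lemma}

For (1), see \cite{Schmid,CKS}. Part (2) follows from
\cite[Theorem 2.9 and Proposition 2.10]{CK} and
\cite[\S\S5.2 and 5.5]{Kashiwara}; the dual formulation is recorded in
\cite[Lemma 2.1]{HLS}. Part (3) is the curvature formula
\cite[Theorem 5.2]{Griffiths} combined with the norm estimates of
\cite{Schmid}.

\subsection{Pullback and descent}

Conditions (I) and (T) make sense for a nef class on any proper
algebraic space. Mixed intersection numbers of nef classes are
nonnegative. Hence, for nef $M_1,\dots,M_r$ and an integral $Z$,
\begin{equation}\label{eq:mixed}
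 \text{the vanishing of }\Bigl(\sum_jt_jM_j\Bigr)^{\dim Z}\cdot Z
 \text{ is independent of }t\in\R_{>0}^r.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\pi:Y\to X$ be a morphism of proper algebraic spaces.
\begin{enumerate}
\item A semiample class on $X$ satisfies \textup{(I)} and \textup{(T)}.
\item If a nef class $L$ satisfies \textup{(I)} or \textup{(T)}, so does
$\pi^*L$.
\item Suppose that $X$ and $Y$ are normal and integral and $\pi$ is
surjective. Then $\pi^*$ is injective on $\Pic(X)_\R$, and a line bundle
on $X$ is semiample if its pullback is.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write the class as $\sum t_jM_j$ with $t_j>0$ and $M_j$
globally generated. By \eqref{eq:mixed}, the morphism defined by
$\bigotimes M_j$ has positive-dimensional null fibres on every $Z$ as in
(I). In (T), each $c^*M_j$ is globally generated of degree zero, hence
trivial.

Condition (T) clearly pulls back. Let $Z\subset Y$ be as in (I). If
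$Z\to\pi(Z)$ is not generically finite, use curves in its fibres.
Otherwise, apply (I) to $\pi(Z)$ and lift the curves over the locus
where this map is \'etale. This proves (2).

For (3), push line bundles and sections forward to the Stein
factorization of $\pi$, and take norms along its finite part.
\end{proof}

\section{Finite diagrams with formal frames}\label{sec:diagrams}

\subsection{Framed diagrams}

A \emph{framing} of a line bundle $A$ on a scheme $B$ is a choice, for
every point $b$, of a generator $e_b$ of the completed stalk
$\widehat A_b$. No relation between different points is imposed.
Framings pull back, and they induce framings of the powers of $A$. An
isomorphism of framed line bundles is one that matches the generators.

\begin{definition}
Let $A$ be a framed ample line bundle on a projective scheme $B$. A
\emph{framed diagram} consists of finite morphisms $p_1,p_2:S\to B$ and
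an isomorphism $\alpha:p_1^*A\to p_2^*A$ of framed line bundles. A
section $s\in H^0(B,A^q)$ is \emph{invariant} if
$\alpha^q(p_1^*s)=p_2^*s$. The diagram \emph{has enough invariants} if
invariant sections generate $A^q$ for some $q>0$, and hence for all
multiples of $q$.
\end{definition}

\begin{theorem}\label{thm:diagram}
Every framed diagram has enough invariants.
\end{theorem}

In particular, the equivalence relation generated by $S$ is finite.
In \cite[Lemma A.3]{HLS} this finiteness is a hypothesis. The next
lemma allows us to impose invariance in stages.

\begin{lemma}\label{lem:quotient}
Suppose that a framed diagram has enough invariants. Then there are a
finite morphism $g:B\to B'$ to a projective scheme, a framed ample line
bundle $A'$ on $B'$, and an isomorphism $g^*A'\simeq A^q$ of framed line
bundles with $q>0$, such that $gp_1=gp_2$ and $\alpha^q$ becomes the
identity of $(gp_1)^*A'$.
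\end{lemma}
\begin{proof}
Invariant generators $s_0,\dots,s_t$ of $A^q$ define a finite morphism
$h:B\to\mathbb P^t$ with $hp_1=hp_2=:r$. Let $B'$ be the relative
spectrum of the coherent algebra
\[
 \mathcal C=\ker\bigl(p_1^*-p_2^*:h_*\cO_B\longrightarrow r_*\cO_S\bigr),
\]
and let $A'$ be the pullback of $\cO(1)$. It remains to frame $A'$.
Let $y\in\mathbb P^t$ have nonzero coordinate $x_i$. The tuple
$(e_b^q/s_i)_{b\in h^{-1}(y)}$ is a unit in the completion of $h_*\cO_B$
at $y$, and its two pullbacks agree. Since completion is exact, it is a
unit of $\widehat{\mathcal C}_y$. Its product with $x_i$ gives the
required generators at the points of $B'$ over $y$.
\end{proof}

\subsection{Traces and finite relations}

For a line bundle $A$ on a smooth projective variety $Y$, put
$V_n(Y)=H^0(Y,\omega_Y\otimes A^n)$. Let $(Y',A')$ be a second such
pair. Suppose that a smooth projective variety $W$ has generically
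finite surjections $p_1:W\to Y$ and $p_2:W\to Y'$, and an isomorphism
$\alpha:p_1^*A\to p_2^*A'$. Pullback and trace of top-degree forms define
\[
 T_{W,n}=p_{2*}\circ\alpha^n\circ p_1^*:V_n(Y)\longrightarrow V_n(Y').
\]
Over a dense open set, $p_{2*}$ is the sum over the sheets. Thus
$T_{W,n}$ is unchanged by birational modifications of $W$.

The next lemma is in the spirit of the holomorphic Lefschetz formula
\cite{AB}. Our fixed scheme can be arbitrarily singular, so we give a
direct proof that does not compute local terms.

\begin{lemma}\label{lem:trace}
Let $A$ be a framed nef and big line bundle on a smooth projective
variety $Y$ of dimension $d\ge1$. Let $p_1,p_2:W\to Y$ be as above, and
let $\alpha:p_1^*A\to p_2^*A$ be an isomorphism of framed line bundles.
If $p_1\ne p_2$, then $\tr T_{W,n}$, for $n\ge1$, is a polynomial in $n$
of degree less than $d$.
\end{lemma}
\begin{proof}
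\emph{Step 1. The class of the diagonal.}
Let $\pi_1,\pi_2$ be the projections of $Y\times Y$, let $\Delta$ be the
diagonal, and put
\[
 f=(p_1,p_2):W\to Y\times Y,\qquad M=\pi_1^*A\otimes\pi_2^*A^{-1}.
\]
We regard $\alpha$ as a trivialization of $f^*M$. Let
$u:\cO_\Delta\to\cO_\Delta\otimes M$ be the canonical isomorphism.

For $n\ge1$, Kawamata--Viehweg vanishing shows that
$\omega_Y\otimes A^n$ has cohomology only in degree $0$, and $A^{-n}$
only in degree $d$. Take a basis $(v_k)$ of $V_n(Y)$ and the dual basis
$(v_k^*)$ of $H^d(Y,A^{-n})$, and set
\[
 \gamma_n=\sum_k\pi_1^*v_k\cup\pi_2^*v_k^*
 \in H^d(Y\times Y,\pi_1^*\omega_Y\otimes M^n).
\]
Since $p_{2*}$ is Serre dual to $p_2^*$, we have
\begin{equation}\label{eq:trace}
 \tr T_{W,n}=\int_Wf^*\gamma_n,
\end{equation}
where $\int_W$ denotes
$H^d(W,p_1^*\omega_Y)\to H^d(W,\omega_W)\to\C$.

By the K\"unneth formula, $\gamma_n$ is Serre dual to the functional
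$\xi\mapsto\pm\int_\Delta\xi$ on
$H^d(Y\times Y,\pi_2^*\omega_Y\otimes M^{-n})$, with a sign independent
of $n$. Serre duality also identifies
$\Ext^d(\cO_\Delta,\pi_1^*\omega_Y)$ with $H^d(\Delta,\omega_\Delta)^\vee$.
Let $\kappa$ correspond to $\pm\int_\Delta$. By functoriality of
duality, $\gamma_n$ is the composite
\begin{equation}\label{eq:diagonal}
 \cO_{Y\times Y}\longrightarrow\cO_\Delta
 \xrightarrow{\ u^n\ }\cO_\Delta\otimes M^n
 \xrightarrow{\ \kappa\otimes1\ }\pi_1^*\omega_Y\otimes M^n[d]
\end{equation}
in the derived category.

\emph{Step 2. The fixed scheme.}
Let $\Phi=f^{-1}(\Delta)$ scheme-theoretically, so that $\dim\Phi<d$.
The derived pullback $\cK=\mathbf Lf^*\cO_\Delta$ is a bounded complex.
Its cohomology sheaves are Tor sheaves, and so are coherent
$\cO_\Phi$-modules. Define an automorphism
\[
 h:\cK\xrightarrow{\ \mathbf Lf^*u\ }\cK\otimes f^*M
 \xrightarrow{\ \alpha\ }\cK.
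\]
Pulling back \eqref{eq:diagonal} and using \eqref{eq:trace}, we obtain
\begin{equation}\label{eq:power}
 \tr T_{W,n}=\ell(h^n\iota).
\end{equation}
Here $\iota\in H^0(W,\cK)$ is the natural map $\cO_W\to\cK$, and
$\ell=\int_W\circ\,\mathbf Lf^*\kappa$. Neither depends on $n$.

Locally, extend $u$ to a frame $\widetilde u$ of $M$. Then $h$ is
locally multiplication by the function $\alpha(f^*\widetilde u)$. On
$\Phi$ the morphisms $p_1$ and $p_2$ coincide, and this function is the
automorphism $\alpha|_\Phi$ of $p_1^*A|_\Phi$. It fixes a generator of
every completed stalk, so it equals $1$. Hence $h$ is the identity on
the cohomology sheaves of $\cK$.

The hypercohomology spectral sequence gives an $h$-stable filtration of
$H^0(W,\cK)$ whose graded pieces are subquotients of
$H^i(\Phi,\mathcal H^{-i}(\cK))$, for $0\le i<d$. Therefore $(h-1)^d=0$
on $H^0(W,\cK)$. The binomial formula and \eqref{eq:power} finish the
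proof.
\end{proof}

\begin{proposition}\label{prop:normal}
A framed diagram in which $B$ and $S$ are normal of pure dimension
$d\ge1$ has enough invariants.
\end{proposition}
\begin{proof}
\emph{Step 1. Framed correspondences.}
Let $B_i$ be the components of $B$. A \emph{framed correspondence} is a
$d$-dimensional closed subvariety $\Gamma\subset B_i\times B_j$, finite
over both factors, whose normalization $\Gamma^\nu$ carries an
isomorphism $\alpha_\Gamma:p_1^*A\to p_2^*A$ of framed line bundles.
This isomorphism is unique.

It suffices to have such an isomorphism on a normal variety $W$ with a
finite surjection to $\Gamma^\nu$. Indeed, its value at $w\in W$ is
determined by the framings, and so depends only on the image of $w$. It
is therefore the pullback of its trace divided by the degree. The
framings can be compared on $W$, because
$\widehat\cO_{\Gamma^\nu,z}\to\prod_{w\mapsto z}\widehat\cO_{W,w}$ is
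injective.

Consequently the images of the components of $S$ are framed
correspondences. So are the diagonals, the transposes of framed
correspondences, and the images of the $d$-dimensional components of
$\Gamma\times_B\Gamma'$ under the two outer projections.

\emph{Step 2. Finiteness.}
Choose projective resolutions $Y_i\to B_i$, and pull back $A$ with its
framing. A framed correspondence $\Gamma\subset B_i\times B_j$ and its
transpose give, after resolution, operators
\[
 T_{\Gamma,n}:V_n(Y_i)\to V_n(Y_j),\qquad
 T^t_{\Gamma,n}:V_n(Y_j)\to V_n(Y_i).
\]
Let $\Gamma'\subset B_i\times B_j$ be another one. Summing over the
sheets above a general point gives
\[
 T^t_{\Gamma',n}\,T_{\Gamma,n}=\sum_WT_{W,n}.
\]
Here $W$ runs over the $d$-dimensional components of
$\Gamma\times_{B_j}\Gamma'$. We resolve each of them so that it maps to
$Y_i\times Y_i$, and equip it with
$\alpha_{\Gamma'}^{-1}\alpha_\Gamma$.

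The two maps $W\to Y_i$ agree only if $\Gamma=\Gamma'$ and $W$ is the
diagonal copy of $\Gamma$. In that case $T_{W,n}$ is multiplication by
$\deg(\Gamma/B_i)$. By vanishing and Riemann--Roch, $\dim V_n(Y_i)$ is a
polynomial for $n\ge1$, with leading term $(A^d\cdot B_i)\,n^d/d!$.
We take the $d$th finite difference. By Lemma~\ref{lem:trace} it kills
the traces of all other components, so
\[
 \sum_{k=0}^d(-1)^{d-k}\binom dk
 \tr\bigl(T^t_{\Gamma',k+1}T_{\Gamma,k+1}\bigr)=
 \begin{cases}
 \deg(\Gamma/B_i)\,(A^d\cdot B_i)>0,&\Gamma=\Gamma',\\
 0,&\Gamma\ne\Gamma'.
 \end{cases}
\]
Thus the tuples $(T_{\Gamma,1},\dots,T_{\Gamma,d+1})$ are linearly
independent in the finite-dimensional space
$\bigoplus_{n=1}^{d+1}\Hom(V_n(Y_i),V_n(Y_j))$. There are therefore only
finitely many framed correspondences.

\emph{Step 3. Norms.}
For $b\in B$, let $R(b)$ be the finite set of points $b''$ such that
$(b'',b)$ lies on a framed correspondence. Let $(b,b')$ be a general
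point of a framed correspondence $\Gamma$. For every $\Gamma'$, the
points of $\Gamma'\times_B\Gamma$ above $(b,b')$ lie on $d$-dimensional
components. Step~1 gives $R(b)\subset R(b')$, and symmetry gives
equality.

Take $q>0$ with $A^q$ globally generated. For $s\in H^0(B,A^q)$, set
\[
 \sigma_j=\prod_\Gamma
 \Nm_{\Gamma^\nu/B_j}\bigl(\alpha_\Gamma^q\,p_1^*s\bigr)
 \in H^0(B_j,A^{qr_j}),\qquad r_j=\sum_\Gamma\deg(\Gamma/B_j),
\]
where $\Gamma$ runs over the framed correspondences in $B\times B_j$.
At a general $b\in B_j$ we have $r_j=|R(b)|$ and
\[
 (\sigma_j/e_b^{qr_j})(b)=\prod_{b''\in R(b)}(s/e_{b''}^q)(b'').
\]
Let $r$ be a common multiple of the $r_j$. The section
$(\sigma_j^{r/r_j})_j$ of $A^{qr}$ is invariant at the general points of
$S$, hence invariant. It is nonzero at any given $b\in B$ if we choose
$s$ without zeros on $R(b)$.
\end{proof}

\subsection{Nonnormal and nonreduced diagrams}

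\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
We use induction on $d=\dim S$, starting with $S=\varnothing$.

\emph{Step 1. Reduced $S$.}
Let $B_0\subset B$ be the reduced union of the two images. Sections of
high powers of $A$ extend from $B_0$ to $B$. Those vanishing on $B_0$
are invariant and generate away from $B_0$. We may thus assume that
$B=B_0$. If $d=0$, the framing is itself an invariant generating
section. Assume that $d\ge1$.

Let $\nu:\widetilde B\to B$ be the normalization, let $C\subset B$ be
the conductor subscheme, and put $\widetilde C=\nu^{-1}(C)$. There is an
exact sequence
\begin{equation}\label{eq:conductor}
 0\longrightarrow\cO_B\longrightarrow\nu_*\cO_{\widetilde B}\oplus\cO_C
 \longrightarrow\nu_*\cO_{\widetilde C}\longrightarrow0.
\end{equation}
Let $\widetilde S$ be the normalization of
$(\widetilde B\times_BS\times_B\widetilde B)_{\red}$. Pulling back $A$,
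its framing and $\alpha$, we obtain a framed diagram
\[
 \widetilde S\sqcup\widetilde C\rightrightarrows\widetilde B\sqcup C,
\]
where $\widetilde C$ maps to $\widetilde B$ and to $C$. Its invariant
sections are those of the original diagram. This follows from
\eqref{eq:conductor}, since $\widetilde S$ surjects onto the reduced
scheme $S$.

Write $\widetilde S=S_d\sqcup S_{<d}$ according to dimension. The
diagram given by $S_d$ involves only the $d$-dimensional components of
$\widetilde B$, and has enough invariants by
Proposition~\ref{prop:normal}. Lemma~\ref{lem:quotient} gives
$g:\widetilde B\sqcup C\to B'$. Composing with $g$ yields a framed
diagram $S_{<d}\sqcup\widetilde C\rightrightarrows B'$, to which
induction applies. The pullbacks of its invariant sections are invariant
under the whole diagram.

\emph{Step 2. Arbitrary $S$.}
By filtering the nilradical, we may assume that there are enough
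invariants for a closed subscheme $S'\subset S$ with square-zero ideal
$J$. By Lemma~\ref{lem:quotient}, we may further assume that $p_1$ and
$p_2$ restrict to the same morphism $r$ on $S'$, and that $\alpha|_{S'}$
is the identity. Then
\[
 \delta=p_1^*-p_2^*:\cO_B\to r_*J,\qquad
 \nabla=\alpha p_1^*-p_2^*:A\to A\otimes r_*J
\]
are a derivation and a $\delta$-connection, in the sense of
Appendix~\ref{sec:appendix}. The induced connection on $A^q$ is
$\alpha^qp_1^*-p_2^*$, so horizontal sections are invariant. The
generators $e_b$ are horizontal because the diagram is framed. We
conclude by Lemma~\ref{lem:horizontal}.
\end{proof}

\section{Semiampleness of Hodge lines}\label{sec:main}

We first prove the criterion. We then verify its hypothesis for
unipotent variations, and finally reduce arbitrary local monodromy to
that case.

\subsection{A characterization of semiample line bundles}

\begin{theorem}\label{thm:criterion}
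Let $L$ be a nef line bundle on a proper algebraic space $X$. Then $L$
is semiample if and only if it satisfies \textup{(I)} and one positive
power $L^a$ is trivial on every null subspace of $X$.
\end{theorem}
\begin{proof}
If $L^a$ is globally generated, its morphism sends every null subspace
into a finite scheme. Together with Lemma~\ref{lem:basic}, this proves
necessity. For the converse, replace $L$ by $L^a$. We show that the
pullback $N$ of $L$ to any proper algebraic space $T\to X$ is semiample.
We use induction on $d=\dim T$; the case $d=0$ is clear.

\emph{Step 1. Compatible frames.}
Call two points of $X$ equivalent if they lie in a connected null
subspace, and choose a point $x$ in each class. The connected null
subspaces $Z\ni x$ form a directed set. Each evaluation
$H^0(Z,L|_Z)\to L(x)$ is a surjection of finite-dimensional spaces, so
\[
 L(x)^\vee\longrightarrow\varinjlim_ZH^0(Z,L|_Z)^\vee
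\]
is injective. Dualizing, we find a compatible family of sections $e_Z$
that are nonzero at $x$. Since $Z$ is connected and proper and $L|_Z$ is
trivial, $e_Z$ is a trivialization. Restriction defines $e_Z$ for every
null subspace. By pullback from the scheme-theoretic image, it is then
defined for every proper $Z\to X$ on which $L$ is numerically trivial.
These trivializations are compatible with all morphisms over $X$.

Let $f:T\to B$ be a morphism to a projective scheme such that
$f_*\cO_T=\cO_B$ and $N$ is numerically trivial on the fibres. Put
$A=f_*N$. By the theorem on formal functions, the trivializations on the
infinitesimal neighbourhoods of $f^{-1}(b)$ give a basis $e_b$ of
$\widehat A_b$ over $\widehat\cO_{B,b}$. Thus $A$ is a framed line
bundle, and $f^*A\simeq N$.

If $N$ is semiample, this applies to its connected contraction, and $A$
is ample. A proper morphism $T'\to T$ induces a morphism $p:B'\to B$ of
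the contractions with $p^*A\simeq A'$, so $p$ is finite. By
compatibility of the $e_Z$, this is an isomorphism of framed line
bundles.

\emph{Step 2. Normal $T$.}
By Chow's lemma, resolution and Lemma~\ref{lem:basic}(3), we may assume
that $T$ is a smooth projective variety. If $N^d>0$, write
$N^k\simeq H\otimes\cO_T(G)$, where $k>0$, the divisor $G$ is effective,
and $H$ and $H\otimes\omega_T^{-1}$ are ample. The stable base locus of
$N$ lies in $G$. For $q\ge k$, Kodaira vanishing gives
$H^1(T,N^q(-G))=0$. By induction $N$ is semiample on the scheme $G$, and
we lift generating sections to $T$.

If $N^d=0$, then null curves pass through very general points of $T$, by
Lemma~\ref{lem:basic}(2). The Hilbert scheme has countably many
components, so one irreducible family of integral null curves dominates
$T$. We take the closure of its parameter space and cut it by
hyperplanes to dimension $d-1$. After normalization and Stein
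factorization, we obtain surjections of normal projective varieties
\[
 T\longleftarrow P\xrightarrow{\ f\ }B,\qquad
 f_*\cO_P=\cO_B,\qquad\dim B=d-1.
\]
All members of the flat family have degree zero and $N$ is nef. Hence
$N_P$ is numerically trivial on every fibre of $f$, and $N_P\simeq f^*A$
by Step~1. Induction applies to a normalized multisection of $f$. By
Lemma~\ref{lem:basic}(3), first $A$ and then $N$ is semiample.

\emph{Step 3. Reduced $T$.}
Let $\widetilde T$ be the normalization, and let $C\subset T$ and
$\widetilde C\subset\widetilde T$ be the conductor subspaces. By Step~2
and induction, $N$ is semiample on these three spaces. Let
$\widetilde T\sqcup C\to B$ and $\widetilde C\to S$ be the contractions.
By Step~1, the maps from $\widetilde C$ to $\widetilde T$ and to $C$
induce a framed diagram $S\rightrightarrows B$. Its invariant sections
are the pairs of sections on $\widetilde T$ and $C$ that agree on
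$\widetilde C$. By the conductor sequence for $T$, these are the
sections on $T$. Theorem~\ref{thm:diagram} shows that $N$ is semiample.

\emph{Step 4. Arbitrary $T$.}
We may assume that $N$ is semiample on a closed subspace $T'\subset T$
with square-zero ideal $J$. Let $f:T'\to B$ be the contraction, with its
framed ample line bundle $A$. We identify the small \'etale sites of $T$
and $T'$, and put $E=R^1f_*J$. The sequences
\[
 0\longrightarrow J\otimes N^q\longrightarrow N^q
 \longrightarrow N^q|_{T'}\longrightarrow0
\]
have connecting maps $\nabla_q:A^q\to A^q\otimes E$. They are computed
by differences of local lifts, and satisfy the product rule because
$J^2=0$. Thus $\delta=\nabla_0$ is a derivation and $\nabla_1$ is a
$\delta$-connection inducing the $\nabla_q$.

We claim that $\nabla_1e_b=0$. Let $\mathfrak a\subset\cO_T$ be the
ideal of the fibre $f^{-1}(b)\subset T'$, and put
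\[
 T_n=V(\mathfrak a^n),\qquad T'_n=T'\cap T_n,\qquad
 J_n=J/(J\cap\mathfrak a^n).
\]
By the Artin--Rees lemma and the theorem on formal functions, the
completion of $\nabla_1$ at $b$ is the inverse limit of the connecting
maps $H^0(T'_n,N)\to H^1(T'_n,J_n\otimes N)$. These kill $e_{T'_n}$,
because it lifts to $e_{T_n}$. This proves the claim.

By Lemma~\ref{lem:horizontal}, horizontal sections generate $A^q$ for
sufficiently divisible $q$. For large $q$ we have
$H^1(B,A^q\otimes f_*J)=0$, so $H^1(T',J\otimes N^q)$ injects into
$H^0(B,A^q\otimes E)$. The horizontal sections therefore lift to $T$,
where they generate $N^q$.
\end{proof}

\subsection{Frames along null subschemes}\label{sec:frames}

In this subsection $X$ is projective, and $\V$ is a polarized complex
variation of CY type with unipotent local monodromy. Renumber its Hodge
bundles so that their types are $(p,-p)$ with $p>0$. Then
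$\V\oplus\overline\V$ is a polarized real variation of weight zero with
the same highest Hodge bundle. We may therefore assume that $\V$ is
real. Let $L=F^m\overline{\mathcal V}$, and apply
Lemma~\ref{lem:limits} to $\mathbb W=\V^\vee$. Put
$\cS=j_*\V_\C^\vee$. Single-valued flat sections extend to the canonical
extension, so there is a map of sheaves in the analytic topology
\begin{equation}\label{eq:pairing}
 \cS\longrightarrow\overline{\mathcal V}{}^\vee\longrightarrow
 \Gr_F^{-m}\overline{\mathcal V}{}^\vee=L^{-1}.
\end{equation}

Consider a real mixed Hodge structure $H$ with $F^{-m}H=H$ and
$\dim\Gr_F^{-m}H=1$. Let $k$ be the weight in which $\Gr_F^{-m}$ occurs.
In Deligne's functorial bigrading \cite[\S2]{CKS}, put
\[
 \lambda(H)=I^{-m,k+m}.
\]
This line maps isomorphically to $\Gr_F^{-m}H$, and it is preserved by
injective morphisms between such structures. By Hodge symmetry, every
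type $(p,q)$ of $H$ has $q\ge-m$, with equality only for $(k+m,-m)$.
Moreover $\overline{I^{p,q}}\equiv I^{q,p}$ modulo
$\bigoplus_{r<q,\,s<p}I^{r,s}$, and this sum is zero for $p=-m$. Hence
\begin{equation}\label{eq:lambda}
 \overline{\lambda(H)}=F^{k+m}\cap W_k,\qquad
 F^{k+m-1}\cap W_{k-1}=0.
\end{equation}

For $x\in X$, let $\lambda_x$ be this line in the limit mixed Hodge
structure of $\V^\vee$. The $N_i$ have type $(-1,-1)$, so they kill it.
Thus $\lambda_x=\lambda(H_x)$ is a canonical line in the stalk $\cS_x$.
The map \eqref{eq:pairing} sends it isomorphically onto $L^{-1}(x)$.

\begin{lemma}\label{lem:curve}
Let $c:C\to X$ be a morphism from a smooth connected projective curve.
Then $\deg c^*L\ge0$. If the degree is zero, the lines $\lambda_{c(t)}$
form a unitary local subsystem of $c^{-1}\cS$ on all of $C$.
\end{lemma}
\begin{proof}
We use the notation of Lemma~\ref{lem:limits}(2). The map
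$\overline{\mathcal H}\to c^*L^{-1}$ is surjective at every $t\in C$,
since $\lambda_{c(t)}\subset\overline{\mathcal H}(t)$. Hence
$\Gr_F^{-m}\overline{\mathcal H}\simeq c^*L^{-1}$. Let $k$ be the weight
in which this piece occurs on $C^\circ$, and let $\overline{\mathcal P}$
be the canonical extension of $\Gr_k^W\mathbb H$. By admissibility the
sheaves $\Gr_F\Gr^W\overline{\mathcal H}$ are locally free, so
$\Gr_F^{-m}\overline{\mathcal P}\simeq c^*L^{-1}$. A polarization then
identifies the highest Hodge bundle $F^{k+m}\overline{\mathcal P}$ with
$c^*L$. Lemma~\ref{lem:limits}(3) gives the inequality.

If the degree is zero, this highest bundle is flat and unitary on
$C^\circ$. By \eqref{eq:lambda}, a local flat section of it has a unique
holomorphic lift $v$ to $F^{k+m}\cap W_k$. By transversality, $\nabla v$
has coefficients in $F^{k+m-1}\cap W_{k-1}=0$. Taking complex
conjugates, we see that the $\lambda_{c(t)}$ form a unitary local system
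on $C^\circ$.

Let $t\in C\setminus C^\circ$. This local system has unipotent, hence
trivial, monodromy around $t$. A flat generator $v'$ and its conjugate
define, on a punctured disc, a morphism to $\mathbb H$ from a constant
real Hodge structure with types $(-m,k+m)$ and $(k+m,-m)$. Passing to
the limit shows that $v'$ spans $\lambda(\overline{\mathcal H}(t))$. By
Lemma~\ref{lem:limits}(2), this line is $\lambda_{c(t)}$. Thus a germ of
$\cS$ spanning $\lambda_{c(t)}$ restricts to a multiple of $v'$ on the
punctured disc, as required.
\end{proof}

\begin{proposition}\label{prop:frames}
If $L$ satisfies \textup{(T)}, there is an integer $a>0$ such that $L^a$
is trivial on every null subscheme $Z\subset X$.
\end{proposition}
\begin{proof}
We may assume that $Z$ is connected. An \emph{algebraic arc} is the
image of a path under a morphism to $Z$ from a smooth connected
projective curve. An \emph{algebraic path} is a finite concatenation of
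algebraic arcs. We use the following fact.
\begin{itemize}
\item[$(*)$] If $\Omega$ is an analytic neighbourhood of $x\in Z$, then
all points of $Z$ near $x$ are joined to $x$ by algebraic paths in
$\Omega$.
\end{itemize}
To see this, let $\rho:\widetilde Z\to Z$ be a projective resolution of
the reduced components. Around each point of $\rho^{-1}(x)$, take a
polydisc in algebraic \'etale coordinates that maps into $\Omega$. Its
points are reached from the centre by moving one coordinate at a time.
Since $\rho$ is proper and surjective, the images of these polydiscs
cover a neighbourhood of $x$.

\emph{Step 1. A local system on $Z$.}
A coordinate polydisc in $X$ has connected intersection with $U$. Two
sections of $\cS$ on it therefore agree if their germs agree at one
point. Hence two sections of $\cS$ along a path agree if they agree at
its starting point.

Represent a generator of $\lambda_x$ by a section $v$ of $\cS$ on a
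polydisc $\Omega$. By Lemma~\ref{lem:curve} and the preceding remark,
the property that $v_y$ spans $\lambda_y$ propagates along algebraic
paths in $\Omega$. By $(*)$, it holds for all $y\in Z$ near $x$. Thus
the $\lambda_y$ form a rank-one local system $\mathbb K\subset\cS|_Z$.
The image of $v$ under \eqref{eq:pairing} generates $L^{-1}$ on a
neighbourhood of $x$ in $X$. Consequently
\begin{equation}\label{eq:flat}
 \mathbb K\otimes_\C\cO_{Z^{\mathrm{an}}}\simeq
 L^{-1}|_{Z^{\mathrm{an}}},
\end{equation}
with the given nonreduced structure on $Z$.

\emph{Step 2. Torsion.}
In the \'etal\'e space of $\mathbb K$, the classes of points joined by
lifts of algebraic paths are open by $(*)$. They are therefore the
connected components. Hence every monodromy value $\zeta\in\C^*$ of
$\mathbb K$ is attained on a closed algebraic path.

After subdividing and deleting constant arcs, we may assume that each
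arc of this path has distinct endpoints in its curve $C_i$. Glue the end
of each arc to the start of the next, cyclically. We obtain a nodal
curve $c:C\to Z$ to which the loop lifts. By (T) and \eqref{eq:flat},
some $c^{-1}\mathbb K^{\otimes n}\otimes\cO_C$ with $n>0$ has a nowhere
vanishing section. The local system is unitary on each $C_i$, so the
maximum principle makes this section flat there. It is thus a flat
section on $C$, and $\zeta^n=1$.

\emph{Step 3. A uniform exponent.}
Continuation along the loop is given by sections of $\cS$ on a closed
chain of polydiscs, consecutive sections agreeing near a common point.
Move these points into $U$, and join them inside the intersections of
the polydiscs with $U$. This exhibits $\zeta$ as an eigenvalue of a
monodromy matrix of $\V^\vee$.

Since $\pi_1(U)$ is finitely generated, all these matrices have entries
in one finitely generated field. The algebraic closure $k_0$ of $\Q$ in
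that field is a number field, and
\[
 [\Q(\zeta):\Q]\le[k_0:\Q]\cdot\rk\V.
\]
Only finitely many roots of unity satisfy this bound. Let $a$ be a
common multiple of their orders. Then $\mathbb K^{\otimes a}$ is
trivial, and so is $L^a|_Z$ by \eqref{eq:flat} and GAGA.
\end{proof}

\subsection{Arbitrary local monodromy}

Let $X$ be projective of dimension $n$, with an ample class $H$. We use
two theorems of Mochizuki \cite[Theorems 1.4 and 1.7]{Moc06} on
parabolic Higgs bundles on $(X,D)$. Stability refers to $H$, and Chern
classes are parabolic.
\begin{enumerate}
\item An adapted pluriharmonic metric exists exactly when the bundle is
polystable with $c_1\cdot H^{n-1}=\ch_2\cdot H^{n-2}=0$. It is unique up
to automorphisms, and hence up to a scalar in the stable case.
\item A stable bundle with $c_1=0$ satisfies $\ch_2\cdot H^{n-2}\le0$.
\end{enumerate}
For $n=1$ the conditions on $\ch_2$ are empty. The perturbation below is
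that of \cite[\S6]{AHL}; we keep track of the grading and of the Hodge
line.

\begin{proposition}\label{prop:weights}
If $X$ is projective, every Hodge line $L$ on $(X,D)$ is a convex
combination of Hodge lines of polarized complex variations of CY type
with quasi-unipotent local monodromy.
\end{proposition}
\begin{proof}
A polarized complex variation is a direct sum of variations with
irreducible local systems \cite[\S\S1.11--1.13]{Deligne}. We keep the
summand containing $F^m$. Its parabolic Higgs bundle $(E,\theta)$ is
stable by (1), since a decomposition would split the local system. It
has $\ch_2\cdot H^{n-2}=0$. It also has $c_1=0$, because the Hodge metric
on $\det E$ is flat.

\emph{Step 1. Moving the weights.}
The parabolic structure consists of a vector bundle on $X$, flags along
the $D_i$, and a vector $w$ of real weights, one for each step of each
flag. For $w'$ near $w$, the same flags define a parabolic Higgs bundle
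$E_{w'}=\bigoplus_pE^p_{w'}$. It is still stable. Indeed, the parabolic
degrees at $w$ of the proper nonzero saturated Higgs subsheaves are
negative and lie in finitely many cosets of $\Z$. They are therefore
bounded away from zero, and all degrees change by $O(|w'-w|)$, uniformly
in the subsheaf.

Let $\Lambda$ be the smallest affine subspace defined over $\Q$ that
contains $w$. An affine function with rational coefficients that
vanishes at $w$ vanishes on $\Lambda$. In particular, $c_1(E_{w'})=0$
for $w'\in\Lambda$ near $w$. The function
\[
 Q(w')=\ch_2(E_{w'})\cdot H^{n-2}
\]
is a polynomial of degree at most two with rational coefficients; see
the formulas in \cite[\S3.1]{Moc06}. By (2), $Q|_\Lambda$ has the local
maximum $0$ at $w$. Its derivatives in rational directions of $\Lambda$
are rational affine functions vanishing at $w$. Hence $Q=0$ on
$\Lambda$.

\emph{Step 2. The new variations.}
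By (1), $E_{w'}$ has an adapted pluriharmonic metric $h$ for every
$w'\in\Lambda$ near $w$. For $|t|=1$, let $g_t$ act on $E^p$ by $t^p$.
It preserves the parabolic structure and multiplies $\theta$ by a scalar
of modulus one. Thus $g_t^*h$ is again adapted and pluriharmonic, and so
is a multiple of $h$. Evaluating on $E^m$ gives $g_t^*h=h$.

The $E^p$ are therefore orthogonal, and $(E,\theta,h)$ defines a
polarized complex variation of CY type \cite[\S8]{Simpson}. Its Hodge
line $L_{w'}$ is the class of the parabolic line bundle $E^m_{w'}$. This
is an affine function of $w'$, with $L_w=L$. For rational $w'$, the
local monodromy is quasi-unipotent by Section~\ref{sec:lines}. Finally,
$w$ is a convex combination of nearby rational points of $\Lambda$.
\end{proof}

\subsection{The semiampleness theorem}

\begin{theorem}\label{thm:main}
Let $(X,D)$ be a log smooth pair with $X$ a proper algebraic space. Let
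$L$ be a nonnegative real combination of Hodge lines of polarized
complex variations of CY type on $X\setminus D$. Then $L$ is nef, and it
is semiample if and only if it satisfies \textup{(I)} and \textup{(T)}.
\end{theorem}
\begin{proof}
We may assume that $X$ is connected. Pass to a smooth projective log
model, apply Proposition~\ref{prop:weights}, and take a Kawamata cover
\cite[Theorem 17]{Kawamata} making the local monodromies unipotent. We
obtain a generically finite surjection $\pi:X'\to X$ from a smooth
projective variety, and an expression
\[
 \pi^*L=\sum_{j=1}^rt_jM_j,\qquad t_j>0.
\]
Here $M_j$ is the Hodge line of a variation $\V_j$ of CY type with
unipotent local monodromy. The $M_j$ are nef by Lemma~\ref{lem:curve},
so $L$ is nef. Necessity of (I) and (T) is Lemma~\ref{lem:basic}(1).

Assume (I) and (T), which then hold for $\pi^*L$. Let
$\Sigma\subset\R^r$ be the smallest linear subspace defined over $\Q$
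that contains $t=(t_j)$. For every linear map $\varphi:\Q^r\to P$ to a
rational vector space,
\begin{equation}\label{eq:rational}
 \varphi_\R(t)=0\text{ in }P\otimes_\Q\R
 \quad\Longrightarrow\quad\varphi(\Sigma\cap\Q^r)=0.
\end{equation}
For $v\in\Sigma\cap\Z_{>0}^r$, the line bundle
$M_v=\bigotimes_jM_j^{v_j}$ is the Hodge line of the unipotent variation
$\bigotimes_j\V_j^{\otimes v_j}$. By \eqref{eq:mixed}, it has the same
null curves as $\pi^*L$ and satisfies (I). It satisfies (T) by
\eqref{eq:rational}, applied with $P=\Pic(C)_\Q$.
Proposition~\ref{prop:frames} and Theorem~\ref{thm:criterion} show that
$M_v$ is semiample.

Now apply \eqref{eq:rational} with $P=\Pic(X')_\Q/\pi^*\Pic(X)_\Q$. A
positive power of $M_v$ is the pullback of a line bundle $L_v$ on $X$,
which is semiample by Lemma~\ref{lem:basic}(3). The vector $t$ is a
positive real combination of finitely many such $v$. Since $\pi^*$ is
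injective, $L$ is a positive real combination of the corresponding
$L_v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:keel}]
Suppose that $L|_{\mathbb E(L)}$ is semiample. It satisfies (I) and (T)
by Lemma~\ref{lem:basic}(1). Every subspace tested in (I) lies in
$\mathbb E(L)$. Every connected curve tested in (T) either maps to a
point or factors through $\mathbb E(L)$. Hence $L$ satisfies both
conditions, and Theorem~\ref{thm:main} applies. The converse is clear.
\end{proof}

\appendix
\section{Horizontal sections}\label{sec:appendix}

Let $E$ be a coherent sheaf on a scheme $B$, and let
$\delta:\cO_B\to E$ be a $\C$-derivation. A \emph{$\delta$-connection}
on a line bundle $A$ is an additive map $\nabla:A\to A\otimes E$ with
$\nabla(fs)=f\nabla s+s\otimes\delta f$. It induces connections
$\nabla_q$ on $A^q$, and extends continuously to completed stalks.
Elements of their kernels are \emph{horizontal}. The following is the
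formal counterpart of \cite[Lemma A.1]{HLS}, from which we take the
Chern class argument in Step~2. From Section~\ref{sec:diagrams} we use
only Lemma~\ref{lem:quotient}.

\begin{lemma}\label{lem:horizontal}
Let $A$ be a framed ample line bundle on a projective scheme $B$, with a
$\delta$-connection for which all the generators $e_b$ are horizontal.
Then horizontal sections generate $A^q$ for all sufficiently divisible
$q>0$.
\end{lemma}
\begin{proof}
We use induction on $k=\dim\Supp E$, starting with $E=0$.

\emph{Step 1. D\'evissage.}
Call $E$ \emph{elementary} if it is killed by the ideal of an integral
closed subscheme of dimension at most $k$. Every $E$ has a finite
filtration $E=E_0\supset E_1\supset\dots\supset E_r=0$ with elementary
quotients. We show that the elementary case implies the general one, by
induction on $r$.

Let $S=\Spec_B(\cO_B\oplus E/E_1)$ be the trivial square-zero extension.
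The formulas
\[
 p_1^*f=f+\delta f,\qquad p_2^*f=f,\qquad\alpha(p_1^*s)=s+\nabla s
\]
define a framed diagram. Its invariant sections are those horizontal
modulo $E_1$, so it has enough invariants by the elementary case. Let
$g:B\to B'$ and $A'$ be given by Lemma~\ref{lem:quotient}. Then
$\delta g^*$ and $\nabla_qg^*$ are a derivation and a connection on $B'$
with values in $g_*E_1$. The framing of $A'$ is horizontal, since it
pulls back to that of $A^q$. The sheaf $g_*E_1$ has a filtration of
length $r-1$ with elementary quotients. Induction gives horizontal
generators on $B'$, and we pull them back.

\emph{Step 2. Generic vanishing.}
Now suppose that $IE=0$, where $I$ is the ideal of an integral subscheme
$Z$ of dimension $l\le k$. The restriction $\delta|_I$ is
$\cO_B$-linear, so $G=\delta(I)$ is a coherent subsheaf. Modulo $G$,
both $\delta$ and $\nabla$ descend to $Z$. Let
$\phi:\Omega_Z^1\to E/G$ be the resulting linear map, and write its
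image as $E'/G$.

A local frame $s$ of $A$ has the form $ue_b$ at $b$, and
$\nabla s=s\otimes u^{-1}\delta u$. Since completion is faithfully flat,
$\nabla$ takes values in $A\otimes E'$. Choose an affine cover of $Z$,
frames $s_i$ with $s_j=g_{ij}s_i$, and forms $\omega_i$ such that
$\nabla s_i\equiv s_i\otimes\phi(\omega_i)$ modulo $G$. The cocycle
\[
 \eta_{ij}=d\log g_{ij}+\omega_i-\omega_j
\]
takes values in $\ker\phi$. On a projective resolution $\widetilde Z$,
it represents $c_1(A)\in H^1(\widetilde Z,\Omega^1)$ up to a nonzero
constant.

Suppose that $\phi$ is generically nonzero. Then $l>0$ and $\ker\phi$
has rank less than $l$. Every $l$-fold wedge product of the $\eta_{ij}$
vanishes generically, and hence identically on $\widetilde Z$. This
gives $A^l\cdot Z=0$, contradicting ampleness. Therefore
$\dim\Supp(E'/G)<k$.

\emph{Step 3. Correction.}
By induction on $k$, applied to $E'/G$, sufficiently divisible powers
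$A^q$ are generated by sections $s$ with
$\nabla_qs\in H^0(B,A^q\otimes G)$. The restriction of $\nabla_q$ to
$IA^q$ is the linear surjection
\[
 1\otimes\delta:A^q\otimes I\longrightarrow A^q\otimes G.
\]
For large $q$ it is surjective on global sections. We can therefore
make $s$ horizontal without changing it on $Z$. These corrected sections
generate along $Z$. Finally, the sections of $I^2A^q$ are horizontal,
and for large $q$ they generate away from $Z$.
\end{proof}

\begin{thebibliography}{BFMT}

\bibitem[AB]{AB} M.~F. Atiyah and R.~Bott, \emph{A Lefschetz fixed point
formula for elliptic complexes II}, Ann. of Math. \textbf{88} (1968),
451--491.

\bibitem[AHL]{AHL} D.~Arapura, F.~Hao and H.~Li, \emph{Vanishing
theorems for parabolic Higgs bundles}, arXiv:1801.02562.

\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri and
J.~Tsimerman, \emph{Baily--Borel compactifications of period images and
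the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bir]{Birkar} C.~Birkar, \emph{The augmented base locus of real
divisors over arbitrary fields}, Math. Ann. \textbf{368} (2017),
905--921.

\bibitem[CK]{CK} E.~Cattani and A.~Kaplan, \emph{Degenerating variations
of Hodge structure}, Ast\'erisque \textbf{179--180} (1989), 67--96.

\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid,
\emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123}
(1986), 457--535.

\bibitem[Del]{Deligne} P.~Deligne, \emph{Un th\'eor\`eme de finitude
pour la monodromie}, in Discrete groups in geometry and analysis, Progr.
Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[Den]{Deng} Y.~Deng, \emph{On the nilpotent orbit theorem of
complex variations of Hodge structure}, arXiv:2203.04266.

\bibitem[Gri]{Griffiths} P.~Griffiths, \emph{Periods of integrals on
algebraic manifolds III}, Publ. Math. IH\'ES \textbf{38} (1970),
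125--180.

\bibitem[HLS]{HLS} Z.~Hu, K.~Liu and Y.~Shen, \emph{Semiampleness of
Hodge line bundles and b-semiampleness of the moduli part},
arXiv:2611.12744.

\bibitem[Kas]{Kashiwara} M.~Kashiwara, \emph{A study of variation of
mixed Hodge structure}, Publ. RIMS \textbf{22} (1986), 991--1024.

\bibitem[Kaw]{Kawamata} Y.~Kawamata, \emph{Characterization of abelian
varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem[Ke1]{Keel99} S.~Keel, \emph{Basepoint freeness for nef and big
line bundles in positive characteristic}, Ann. of Math. \textbf{149}
(1999), 253--286.

\bibitem[Ke2]{Keel03} S.~Keel, \emph{Polarized pushouts for finite
fields}, arXiv:math/0204243.

\bibitem[Mo1]{Moc06} T.~Mochizuki, \emph{Kobayashi--Hitchin
correspondence for tame harmonic bundles and an application},
Ast\'erisque \textbf{309} (2006); arXiv:math/0411300.

\bibitem[Mo2]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild
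pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Sch]{Schmid} W.~Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. \textbf{22} (1973),
211--319.

\bibitem[Sim]{Simpson} C.~Simpson, \emph{Constructing variations of
Hodge structure using Yang--Mills theory and applications to
uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\end{thebibliography}
\end{document}
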